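\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fl}{{\mathbb F}\ell}
\newcommand{\ulambda}{\underline{\lambda}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\newcommand{\demph}[1]{{\sl #1}}

\title{Galois Groups of Schubert Problems on Flag Manifolds}
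\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for the Galois groups of all Schubert problems on all flag manifolds of type $A$. Every such problem is the top of a tower of Schubert problems with the same reference flags. The Galois group of each step is either doubly transitive, or else an alternating or symmetric group acting on subsets of a fixed size, as in the examples of Derksen and Vakil. Thus every primitive Schubert Galois group is of one of these two kinds, and every other nontrivial Schubert problem is fibered over a nontrivial Schubert problem with fewer solutions. It follows that many finite simple groups are never composition factors of Schubert Galois groups in type $A$. These results hold for flags of subrepresentations of a generic representation of any quiver.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
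\section*{Introduction}

The solutions to a problem in enumerative geometry are permuted by a Galois group, which is smaller than the symmetric group when there are hidden relations among them. This point of view goes back to Jordan~\cite{J1870}, whose examples included the 27 lines on a cubic surface, and it was developed in terms of monodromy by Harris~\cite{Ha79}. The Schubert calculus has become the main source of examples. The inverse Galois problem for the Schubert calculus asks which permutation groups arise there, and what geometry accounts for the small ones.

The first small Schubert Galois groups were found by Derksen and Vakil~\cite{Va06}. They are symmetric groups acting on subsets of a fixed size. On the other side, the Galois group contains the alternating group for Grassmannians of 2-planes~\cite{BdCS}, and it is doubly transitive for Grassmannians of 3-planes and for special Schubert problems~\cite{SW}. A census of the problems involving 4-planes in $\CC^8$ and $\CC^9$ showed that, apart from Derksen's, each one whose group does not contain the alternating group is fibered over a smaller Schubert problem~\cite{GIVIX}. Sottile, Williams, and Ying~\cite{SWY} extended one of these constructions to a composition of Schubert problems, and proved that many compositions are fibered. Such evidence led to the proposal that Schubert Galois groups in type $A$ are assembled from symmetric groups by wreath products; see the survey~\cite{SY}.

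These works construct fibrations for particular families of problems. We show that fibrations and the phenomenon of Derksen and Vakil account for every failure of double transitivity, on every flag manifold of type $A$. Call a permutation group \demph{basic} if it is doubly transitive, or if it is an alternating or symmetric group of degree $b$ acting on subsets of size $k$, where $2\leq k\leq b-2$. Our main result (Theorem~\ref{Th:main}) places any Schubert problem at the top of a tower of Schubert problems in which every step has a basic Galois group. There is no restriction on the conditions or on the number of subspaces in the flags. In particular, every primitive Schubert Galois group is basic (Corollary~\ref{C:primitive}), so the group of the 27 lines never occurs, and the composition factors of all Schubert Galois groups are severely restricted (Corollary~\ref{C:factors}). We do not prove that the doubly transitive steps are full symmetric groups; see Remark~\ref{R:open}.

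We work with flags of subrepresentations of a generic representation $M$ of a quiver. For Grassmannians this translation is due to Derksen, Schofield, and Weyman~\cite{DSW}, building on~\cite{Schofield}, and Fei~\cite{Fei} has studied characteristic classes of the resulting flag varieties. We use King's notion of stability~\cite{King}, which Derksen and Weyman~\cite{DW} applied to product formulas for Littlewood-Richardson numbers. As in~\cite{SW}, we sort pairs of solutions by their relative position. The new ingredient is a way to compare two positions. The connected group $\GL_e$ acts on $M^{\oplus e}$, and it interpolates between all the ways of matching one list of $e$ solutions with another. This forces two positions to agree unless a certain cohomology group is nonzero. From a nonzero class we extract a smaller Schubert problem.

Section~\ref{S:flags} introduces flags in a generic representation and their null subflags. Section~\ref{S:pairs} treats pairs of flags and proves two transitivity theorems. In Section~\ref{S:Galois} we state the structure theorem, draw its consequences, and prove it.

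%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flags in a generic representation}\label{S:flags}

We describe the varieties of flags in a generic representation by means of two-term complexes. We then attach to each flag a family of subflags, among which the auxiliary problems will be found.

\subsection{Chains and flags}
Fix a finite quiver $Q$ and a dimension vector, and let $B$ be the complex vector space of representations of that dimension. Set $K:=\CC(B)$ and $\Gamma:=\Gal(\Kb/K)$. The generic point of $B$ gives the \demph{generic representation} $M$, which we regard as a representation over $\Kb$. All representations below are finite-dimensional over $\Kb$. The group $\Gamma$ acts semilinearly on $M$ and permutes its subrepresentations. We write $\Gamma_x$ for the stabilizer of any object $x$.

Fix $r\geq1$ and write $[r]:=\{1,\dotsc,r\}$. A \demph{chain} is a diagram $Y=(Y_1\to\dotsb\to Y_r)$ of representations of $Q$. Chains form an abelian category. A \demph{flag} $F$ in a representation $N$ is a chain of subrepresentations $F_1\subseteq\dotsb\subseteq F_r$, with equalities allowed, and we set $F_{r+1}:=N$. Its \demph{type} is the list of dimension vectors of the $F_i$. Its quotient $N/F$ is the chain $N/F_1\to\dotsb\to N/F_r$. Inclusions, sums, and intersections of flags are taken term by term, so that a \demph{subflag} $A\subseteq F$ is a flag with $A_i\subseteq F_i$ for all $i$.

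A chain $Y$ gives a chain of vector spaces $Y(v)$ at each vertex $v$, and a map $Y(a)\colon Y(u)\to Y(v)$ for each arrow $a\colon u\to v$. For chains $Y,Z$, let $\cR(Y,Z)$ be the complex in degrees $0$ and $1$
\[
 \bigoplus_v\Hom(Y(v),Z(v))\ \xrightarrow{\ d\ }\ \bigoplus_{a\colon u\to v}\Hom(Y(u),Z(v))\,,
\]
where $(dg)_a:=Z(a)g_u-g_vY(a)$ and the summands consist of maps of chains of vector spaces. Then $H^0\cR(Y,Z)=\Hom(Y,Z)$.

Among chains of vector spaces, those with injective maps are projective objects and those with surjective maps are injective objects. Consequently, for any flags $F$ and $G$,
\begin{equation}\label{Eq:exact}
 \text{the functors }\ \cR(F,-)\ \text{ and }\ \cR(-,N/G)\ \text{ are exact.}
\end{equation}
In both cases the Euler characteristic of $\cR(Y,Z)$ is
\[
 \chi(Y,Z)\ :=\ \sum_{i=1}^r\langle Y_i,Z_i\rangle-\sum_{i=1}^{r-1}\langle Y_i,Z_{i+1}\rangle\,,
\]
where $\langle\,,\rangle$ is the Euler form of $Q$. This is a bilinear function of the dimension vectors.

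For representations $N,\tilde N$, let $\cH(N,\tilde N)$ be the complex defined like $\cR$, with vector spaces in place of chains. Given flags $G$ in $N$ and $\tilde G$ in $\tilde N$, the linear maps that send $G_i$ into $\tilde G_i$ for all $i$ form a subcomplex $\cP$, and restriction gives
\begin{equation}\label{Eq:quotient}
 \cH/\cP\ =\ \cR(G,\tilde N/\tilde G)\,.
\end{equation}

Write $\Fl_\beta(M)$ for the projective scheme of flags of type $\beta$ in $M$. A \demph{component} will mean an irreducible component of some $\Fl_\beta(M)$. The following argument is standard; see~\cite{Schofield} for $r=1$.

\begin{lemma}\label{L:smooth}
For every $F\in\Fl_\beta(M)$ we have $H^1\cR(F,M/F)=0$. The scheme $\Fl_\beta(M)$ is smooth of pure dimension $\chi(F,M/F)=\dim\Hom(F,M/F)$, and $\Gamma$ permutes its components transitively.
\end{lemma}

\begin{proof}
The pairs $(N,G)$ with $N\in B$ and $G$ a flag of type $\beta$ in $N$ form a vector bundle $X_\beta$ over a product of flag manifolds. Its tangent space at $(N,G)$ is
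\begin{equation}\label{Eq:tangent}
 \{(\delta,g)\in\cH^1\times(\cH^0/\cP^0)\mid \delta+dg\in\cP^1\}\,.
\end{equation}
Thus the differential of $X_\beta\to B$ has kernel $H^0(\cH/\cP)$ and cokernel $H^1(\cH/\cP)$. The geometric generic fiber of this map is $\Fl_\beta(M)$. The assertions follow from generic smoothness and the irreducibility of $X_\beta$.
\end{proof}

Each flag $F$ in $M$ therefore lies in a unique component. We call $F$ \demph{isolated} if this component is a point, equivalently, if $\Hom(F,M/F)=0$. Then $\cR(F,M/F)$ is acyclic, and the flags of the same type as $F$ form one finite $\Gamma$-orbit.

\subsection{Null subflags}
Let $\sigma$ be a linear function of the dimension vector of a chain. A chain $Y$ is \demph{$\sigma$-semistable} if $\sigma(Y)=0$ and $\sigma(Y')\geq0$ for all $Y'\subseteq Y$. These chains form an abelian subcategory that is closed under extensions~\cite{King}. Its simple objects are called \demph{$\sigma$-stable}, and the \demph{factors} of a semistable chain are its Jordan-H\"older factors in this subcategory.

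Let $F$ be a flag in $M$ and set $\sigma_F:=\chi(-,M/F)$, which depends only on the type of $F$. If $A\subseteq F$, then $H^1\cR(A,M/F)$ is a quotient of $H^1\cR(F,M/F)$, by~\eqref{Eq:exact}. Hence
\begin{equation}\label{Eq:nonneg}
 H^1\cR(A,M/F)=0\qquad\text{and}\qquad \sigma_F(A)=\dim\Hom(A,M/F)\geq0\,.
\end{equation}

\begin{definition}
A subflag $A\subseteq F$ is \demph{null in $F$} if $\sigma_F(A)=0$, equivalently, if $\Hom(A,M/F)=0$.\hfill$\diamond$
\end{definition}

Null subflags are $\sigma_F$-semistable, and a sum of null subflags is null. A flag is isolated exactly when it is null in itself. Every factor $J$ of a null subflag is a quotient of a null subflag, and so
\begin{equation}\label{Eq:factor}
 \Hom(J,M/F)=0\,.
\end{equation}

\begin{lemma}\label{L:constant}
If $A$ is null in $F$, then every member of the component of $A$ is a null subflag of every member of the component of $F$.
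\end{lemma}

\begin{proof}
By semicontinuity, $\Hom(A',M/F')=0$ for $(A',F')$ in a dense open subset of the product of the two components. For such pairs the natural map $A'\to M/F'$ vanishes, so $A'\subseteq F'$. This condition is closed, so it holds for all pairs. Finally, $\sigma_{F'}(A')=\sigma_F(A)=0$.
\end{proof}

All members of a component $C$ thus have the same null subflags. We call the largest of these the \demph{core} of $C$.

\begin{lemma}\label{L:core}
The core of a component is isolated.
\end{lemma}

\begin{proof}
Let $A$ be the core of $C$ and let $F\in C$. Suppose that $\psi\colon A\to F/A$ has image $A'/A$. Then $\sigma_F(A')=\sigma_F(A/\ker\psi)=-\sigma_F(\ker\psi)\leq0$. So $A'$ is null, and $\psi=0$ by the maximality of $A$. As $\Hom(A,M/F)$ also vanishes, $\Hom(A,M/A)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pairs of flags}\label{S:pairs}

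The orbit of a pair of components is determined by a relative position. We introduce a complex $\cD$ that controls how positions change. When it is acyclic we obtain an inequality between positions, and when it is not we obtain a null subflag. Together these give the transitivity theorems of \S\ref{SS:transitive}.

\subsection{Relative position}
A \demph{triple} $z=(N,G,G')$ is a representation with two flags. Its \demph{position} $w$ is the array of numbers $\dim (G_i\cap G'_j)(v)$, for $i,j\in[r{+}1]$ and all vertices $v$. We compare positions entry by entry. Each space $N(v)$ has a basis compatible with both flags. Hence the pairs of flags of vector spaces with position $w$ form one orbit of $\prod_v\GL(N(v))$, and the triples with position $w$ on these vector spaces form a vector bundle $X_w$ over that orbit. In particular, $X_w$ is smooth and irreducible.

Let $z=(N,G,G')$ and $\tilde z=(\tilde N,\tilde G,\tilde G')$ be triples. Their first flags define a subcomplex $\cP$ of $\cH=\cH(N,\tilde N)$, and their second flags define a subcomplex $\cP'$. Set
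\[
 \cD(z,\tilde z)\ :=\ \cH/(\cP+\cP')\qquad\text{and}\qquad \cB(z,\tilde z)\ :=\ \cP/(\cP\cap\cP')\,.
\]
When the triples vary with fixed positions, these are complexes of vector bundles, so the vanishing of any of their cohomology groups is an open condition.

For components $C,C'$, let $w(C,C')$ be the position of $(M,F,F')$ for $(F,F')$ in a dense open subset of $C\times C'$. We call any triple $(M,F,F')$ with $(F,F')\in C\times C'$ and position $w(C,C')$ a \demph{general triple}.

\begin{lemma}\label{L:position}
If $w(C,C')=w(\tilde C,\tilde C')$, then some element of $\Gamma$ takes $(C,C')$ to $(\tilde C,\tilde C')$. If $z$ is a general triple, then $\cD(z,z)$ is acyclic and $H^1\cB(z,z)=0$.
\end{lemma}

\begin{proof}
Let $w=w(C,C')$. One component of the geometric generic fiber of $X_w\to B$ is a dense open subset of $C\times C'$. As $X_w$ is irreducible, $\Gamma$ permutes the components of this fiber transitively. This proves the first statement.

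Let $z$ be a general triple with position $w$. The fiber has dimension $\dim X_w-\dim B$, which is the Euler characteristic of $\cH/(\cP\cap\cP')$. By Lemma~\ref{L:smooth} and~\eqref{Eq:quotient}, $\dim C\times C'$ is the Euler characteristic of $\cH/\cP\oplus\cH/\cP'$. The exact sequence
\[
 0\to\cH/(\cP\cap\cP')\to\cH/\cP\oplus\cH/\cP'\to\cD\to0
\]
shows that $\cD$ has Euler characteristic zero. Since $H^1(\cH/\cP')=0$, the exact sequence $0\to\cB\to\cH/\cP'\to\cD\to0$ gives $H^1\cD=0$. Then $H^0\cD=0$, and therefore $H^1\cB=0$.
\end{proof}

\subsection{Comparing positions}
We first suppose that cohomology vanishes.

\begin{lemma}\label{L:mixing}
Let $z^c=(M,F^c,F'^c)$ for $c\in[e]$ be triples with the same position $w$, and suppose that $H^0\cD(z^c,z^{c'})=0$ for all $c,c'\in[e]$. Then for every permutation $\pi$ of $[e]$, the sum of the positions of the $e$ triples $(M,F^c,F'^{\pi(c)})$ is at least $ew$.
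\end{lemma}

\begin{proof}
Let $z=(M^{\oplus e},G,G')$ be the direct sum of the $z^c$. It has position $ew$, and $H^0\cD(z,z)=0$. Let $\cY$ be the scheme of all triples on the vector spaces of $M^{\oplus e}$ whose flags have the types of $G$ and $G'$. It contains $X_{ew}$.

By~\eqref{Eq:tangent}, a tangent vector to $\cY$ at $z$ is represented by $\delta\in\cH^1$ and $g,g'\in\cH^0$ with $\delta+dg\in\cP^1$ and $\delta+dg'\in\cP'^1$. Here $g$ and $g'$ are taken modulo $\cP^0$ and $\cP'^0$, respectively. The class of $g-g'$ in $\cD^0$ is a cocycle, so it is zero, and we may choose the representatives so that $g=g'$. Then $\delta+dg\in\cP^1\cap\cP'^1$, which says that the vector is tangent to $X_{ew}$. Thus the smooth locally closed subscheme $X_{ew}$ has the same tangent space at $z$ as $\cY$ does. It therefore contains a neighborhood of $z$ in $\cY$.

The group $\GL_e$ acts on $M^{\oplus e}=M\otimes\Kb^e$ by automorphisms of representations, so $g\mapsto(M^{\oplus e},G,gG')$ is a morphism $\GL_e\to\cY$. These triples have position $ew$ for $g$ in a neighborhood of the identity. As $\GL_e$ is irreducible and the dimension of an intersection is upper semicontinuous, their position is at least $ew$ for every $g$. Now let $g$ be a permutation matrix.
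\end{proof}

We next suppose that cohomology does not vanish. The proof builds a subobject by enlarging a test representation, in the spirit of~\cite{CB,IQS}.

\begin{lemma}\label{L:extract}
Let $z=(M,F,F')$ and $\tilde z=(M,\tilde F,\tilde F')$ be general triples with the same position $w$, and suppose that $\cD(z,\tilde z)$ is not acyclic. Then $F$ has a null subflag $A$ with $A\not\subseteq\tilde F$ such that
\begin{equation}\label{Eq:star}
 A_i\subseteq F'_i\quad\text{for every $i\in[r]$ with }\ F_{i+1}\subseteq F'_{i+1}\,.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1: Test triples.}
Choose $y\in X_w(\Kb)$ so that $\cD(z,y)$ is acyclic and $H^1\cB(y,\tilde z)=H^1\cB(y,y)=0$. This is possible because $X_w$ is irreducible and each of these open conditions holds for $y=z$ or for $y=\tilde z$, by Lemma~\ref{L:position}.

Given a triple $t$ and $\delta\in(\cP^1\cap\cP'^1)(y,t)$, let $t_\delta$ be the triple whose vector spaces and flags are those of $t\oplus y$, and in which an arrow $a$ acts by
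\[
 \begin{pmatrix}t(a)&\delta_a\\0&y(a)\end{pmatrix}.
\]
Let $\cT$ be the smallest class of triples that contains $\tilde z$ and is closed under $t\mapsto t_\delta$. The sequence $0\to t\to t_\delta\to y\to0$ splits on the level of vector spaces with two flags, so $\cD(z,-)$ and $\cB(y,-)$ take it to exact sequences of complexes. By our choice of $y$ and induction, for all $t\in\cT$,
\begin{enumerate}
\item[(a)] the map $H^1\cD(z,t)\to H^1\cD(z,t_\delta)$ is an isomorphism, and
\item[(b)] $H^1\cB(y,t)=0$, that is, $\cP^1=(\cP^1\cap\cP'^1)+d\cP^0$ for the pair $(y,t)$.
\end{enumerate}

{\bf Step 2: The subflag.}
For a triple $t=(N,G,G')$, write $W_t:=N/G$. By~\eqref{Eq:quotient} there is a surjection
\[
 q_t\ \colon\ \cR^1(F,W_t)\ \longrightarrow\ H^1\cD(z,t)\,.
\]
Say that a subflag $A\subseteq F$ is \demph{sufficient} if $q_t$ vanishes on the subspace $\cR^1(F/A,W_t)$ for every $t\in\cT$. The flag $F$ is sufficient. Since $F/(A\cap A')$ embeds in $F/A\oplus F/A'$, exactness~\eqref{Eq:exact} gives
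\[
 \cR^1(F/(A\cap A'),W_t)\ =\ \cR^1(F/A,W_t)+\cR^1(F/A',W_t)\,.
\]
Hence there is a smallest sufficient subflag $A$. Each $q_t$ factors through $\cR^1(A,W_t)$, and then through $H^1\cR(A,W_t)$, because $\cR^0(F,W_t)\to\cR^0(A,W_t)$ is onto. We also write $q_t$ for these induced maps.

The complex $\cD(z,\tilde z)$ has the same Euler characteristic as $\cD(z,z)$, which is zero. As it is not acyclic, $H^1\cD(z,\tilde z)\neq0$. Therefore $H^1\cR(A,M/\tilde F)\neq0$, and $A\not\subseteq\tilde F$ by~\eqref{Eq:nonneg}.\smallskip

{\bf Step 3: $A$ is null.}
Let $\psi\in\Hom(A,W_y)$ and $t\in\cT$. An element $\delta\in\cP^1(y,t)$ induces maps $W_y(u)\to W_t(v)$ for the arrows $u\to v$, and so it gives $\delta\psi\in\cR^1(A,W_t)$. We claim that $q_t(\delta\psi)=0$. By (b), there are two cases to check. If $\delta=dg$ with $g\in\cP^0$, then $\delta\psi=d(g\psi)$ is a coboundary. If $\delta\in\cP^1\cap\cP'^1$, then the image of $\delta\psi$ in $\cR^1(A,W_{t_\delta})$ is the coboundary of $(0,\psi)$. Thus $q_t(\delta\psi)$ maps to zero in $H^1\cD(z,t_\delta)$, and the claim follows from (a).

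Every element of $\cR^1(A/\ker\psi,W_t)$ has the form $\delta\psi$. Indeed, $A/\ker\psi$ embeds in $W_y$ and $W_t(v)$ is an injective object, so any map $(A/\ker\psi)(u)\to W_t(v)$ extends to $W_y(u)$. Lifting the first term of this extension gives a linear map that respects the first flags and induces the extension. The claim now shows that $\ker\psi$ is sufficient, so $\psi=0$.

Thus $\Hom(A,W_y)=0$, and $\sigma_F(A)=\chi(A,W_y)\leq0$. By~\eqref{Eq:nonneg}, $A$ is null.\smallskip

{\bf Step 4: Condition~\eqref{Eq:star}.}
Suppose that $F_{i+1}\subseteq F'_{i+1}$. Define a subflag $F^\sharp\subseteq F$ by $F^\sharp_j:=F_j\cap F'_i$ for $j\leq i$ and $F^\sharp_j:=F_j$ for $j>i$. It is enough to show that $F^\sharp$ is sufficient. Let $t=(N,G,G')\in\cT$. Its position is a multiple of $w$, so $G_{i+1}\subseteq G'_{i+1}$.

Elements of $\cR^1(F/F^\sharp,W_t)$ are represented by linear maps $M(u)\to N(v)$ that send $F^\sharp_j$ into $G_j$ for all $j$. Choose bases of $M(u)$ and $N(v)$ compatible with both flags. The space of such maps is spanned by the matrix units that it contains. Let $x\mapsto x'$ be one of them, and let $p$ be minimal with $x\in F_p$. If $x\in F^\sharp_p$, then $x'\in G_p$ and this matrix unit lies in $\cP^1$. Otherwise $p\leq i$ and $x\notin F'_i$. Then $x\in F^\sharp_{i+1}$, so $x'\in G_{i+1}\subseteq G'_{i+1}$, and the matrix unit lies in $\cP'^1$. In either case it is zero in $\cD^1(z,t)$.
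\end{proof}

\begin{proposition}\label{P:compare}
Let $C,C'$ be components and let $H$ be a subgroup of $\Gamma$. Suppose that for every general triple $(M,F,F')$ with $(F,F')\in C\times C'$, each null subflag of $F$ satisfying~\eqref{Eq:star} is contained in every member of $hC$, for all $h\in H$. Then $w(C,hC')\geq w(C,C')$ for all $h\in H$.
\end{proposition}

\begin{proof}
Let $\bar H$ be the finite permutation group induced by $H$ on the set of all conjugates of $C$ and of $C'$. Choose $F^g\in gC$ and $F'^g\in gC'$ for $g\in\bar H$ so that all triples $(M,F^g,F'^{g'})$ are general. Each $z^g:=(M,F^g,F'^g)$ has position $w(C,C')$.

If some $\cD(z^g,z^{g'})$ were not acyclic, then Lemma~\ref{L:extract} would give a null subflag of $F^g$ that satisfies~\eqref{Eq:star} for $z^g$ and is not contained in $F^{g'}$. Applying a lift of $g^{-1}$ to $H$ would contradict the hypothesis. So we may use Lemma~\ref{L:mixing} with the permutation $g\mapsto gh$ of $\bar H$. Every triple $(M,F^g,F'^{gh})$ has position $w(gC,ghC')=w(C,hC')$, and the inequality follows.
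\end{proof}

\subsection{Two transitivity theorems}\label{SS:transitive}
The first theorem reduces the Galois action on components to the action on isolated flags.

\begin{theorem}\label{Th:core}
A component and its core have the same stabilizer in $\Gamma$.
\end{theorem}

\begin{proof}
Let $A$ be the core of $C$. Clearly $\Gamma_C\subseteq\Gamma_A$. For $h\in\Gamma_A$, the component $hC$ also has core $A$. So the hypothesis of Proposition~\ref{P:compare} holds for $H=\Gamma_A$ and any $C'$. Taking $C'=C$ and then $C'=hC$ gives $w(C,hC)=w(C,C)$. By Lemma~\ref{L:position}, the pair $(C,hC)$ is conjugate to $(C,C)$. Hence $hC=C$.
\end{proof}

\begin{theorem}\label{Th:transitive}
Let $F$ and $F'$ be isolated flags, let $A$ be maximal among the proper null subflags of $F$, and suppose that $A\subseteq F'$. Then $\Gamma_A\cap\Gamma_{F'}$ acts transitively on
\[
 \{hF\mid h\in\Gamma_A\ \text{ and }\ hF\not\subseteq F'\}\,.
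\]
In particular, if the orbit $\Gamma_AF$ has more than one element, then $\Gamma_A$ acts doubly transitively on it.
\end{theorem}

\begin{proof}
We may assume that this set is nonempty and, after replacing $F$ by a member, that $F\not\subseteq F'$. Let $i$ be maximal with $F_i\not\subseteq F'_i$. If $A'$ is a null subflag of $F$ satisfying~\eqref{Eq:star}, then $(A+A')_i\subseteq F'_i$. So $A+A'$ is a proper null subflag, and $A'\subseteq A$ by maximality. Thus $A'\subseteq hF$ for all $h\in\Gamma_A$, and Proposition~\ref{P:compare} gives $w(F,hF')\geq w(F,F')$ for all $h\in\Gamma_A$.

Suppose that $h\in\Gamma_A$ and $hF\not\subseteq F'$. Set $F'':=h^{-1}F'$. Then $A\subseteq F''$ and $F\not\subseteq F''$, so the same argument applies to $F''$, and we conclude that $w(F,F'')=w(F,F')$. By Lemma~\ref{L:position}, there is $\gamma\in\Gamma$ with $\gamma F=F$ and $\gamma F'=F''$. Both $A$ and $\gamma A$ are null in $F$ and contained in $F''$. Their sum is therefore a proper null subflag, so $\gamma A=A$. Now $h\gamma$ fixes $A$ and $F'$, and it takes $F$ to $hF$.

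The last statement is the case $F'=F$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Galois groups of Schubert problems}\label{S:Galois}

We relate solutions of Schubert problems to isolated flags for a star-shaped quiver. We then state the structure theorem and its consequences, and deduce it from a theorem valid for every quiver.

\subsection{Schubert problems and isolated flags}
Consider the manifold of flags $F_1\subseteq\dotsb\subseteq F_r\subseteq\CC^n$ of subspaces with given dimensions. We allow repeated subspaces, as well as $0$ and $\CC^n$. For a complete flag $E$, a \demph{Schubert condition} prescribes all the numbers $\dim F_i\cap E_j$, and it defines a Schubert cell. A \demph{Schubert problem} $\ulambda$ is a list of $s$ conditions whose codimensions add up to the dimension of the manifold.

Let $L$ be the function field of the variety of $s$-tuples of complete flags in $\CC^n$, and let $E^1,\dotsc,E^s$ be the tautological \demph{reference flags} over $L$. The \demph{solutions} of $\ulambda$ are the $\overline L$-points in the intersection of the $s$ corresponding cells. By Kleiman's Theorem~\cite{Kleiman}, any nonempty intersection of Schubert cells for these flags has the expected dimension. So there are finitely many solutions, and replacing the cells by their closures adds none. We consider only problems having a solution, and call them \demph{nontrivial} if they have at least two. The \demph{Galois group} $\Gal_{\ulambda}$ is the group of permutations of the solutions induced by $\Gal(\overline L/L)$. Write $L(F)$ for the field of definition of a solution $F$.

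Let $Q$ be the quiver with a central vertex and $s$ arms of length $n-1$ oriented toward it. Assign the dimensions $1,\dotsc,n-1$ along each arm and $n$ at the center. All maps in the generic representation $M$ are injective, and we identify its $\ell$th arm with $E^\ell$. A representation with injective maps amounts to $s$ complete flags together with a basis for each of their proper subspaces. Hence $K$ is purely transcendental over $L$, and $\Gamma$ maps onto $\Gal(\overline L/L)$. For a flag $A$ in $M$, let $A^\circ$ be its flag of subspaces at the central vertex.

\begin{lemma}\label{L:dictionary}
Every solution of a Schubert problem equals $A^\circ$ for some isolated flag $A$ in $M$. Conversely, if $A$ is isolated, then $A^\circ$ is a solution of a Schubert problem, and $\Gamma_{A^\circ}=\Gamma_A$.
\end{lemma}

\begin{proof}
A solution $F$ extends to a flag $A$ in $M$ by taking the subspaces $F_i\cap E^\ell_j$ along the arms. If $A'$ has the same type as $A$, then $A'^\circ$ lies in the closures of the cells. So it is a solution, and a comparison of dimensions shows that $A'$ is its extension. Thus there are finitely many flags of this type, and $A$ is isolated.

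Conversely, let $A$ be isolated, and consider the $s$ Schubert cells containing $A^\circ$. If $F$ lies in all of them, then for each $\ell$ there is $g_\ell\in\GL_n$ that fixes $E^\ell$ and takes $A^\circ$ to $F$. Applying $g_\ell$ to the $\ell$th arm of $A$, for every $\ell$, gives a flag of the same type as $A$ with central part $F$. So the cells have a finite nonempty intersection, and they define a Schubert problem.

The common stabilizer of $A^\circ$ and $E^\ell$ in $\GL_n$ is the group of units of an algebra, so it is connected. Since $A$ is isolated, this group fixes each subspace of $A$ on the $\ell$th arm. Using a basis compatible with $A^\circ$ and $E^\ell$, we see that its invariant subspaces are sums of the intersections $A^\circ_i\cap E^\ell_j$. Hence every element of $\Gamma$ that fixes $A^\circ$ also fixes $A$.
\end{proof}

\subsection{The structure theorem}
Recall that a permutation group is \demph{basic} if it is doubly transitive, or if it is the alternating or symmetric group on $[b]$ acting on the subsets of size $k$, where $2\leq k\leq b-2$.

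\begin{theorem}\label{Th:main}
Let $F$ be a solution of a Schubert problem on a manifold of $r$-step flags in $\CC^n$. There are flags
\[
 A^0\ \subset\ A^1\ \subset\ \dotsb\ \subset\ A^m=F\,,
\]
each a solution of a Schubert problem on $r$-step flags in $\CC^n$ with the same reference flags, such that
\[
 L=L(A^0)\ \subsetneq\ L(A^1)\ \subsetneq\ \dotsb\ \subsetneq\ L(A^m)=L(F)\,.
\]
For each $j\in[m]$, the Galois group $G_j$ that permutes the conjugates of $A^j$ over $L(A^{j-1})$ is basic.
\end{theorem}

Geometrically, the branched cover given by the Schubert problem factors birationally through the branched covers of these other Schubert problems, and each step has basic monodromy. In particular, $\Gal_{\ulambda}$ embeds in the iterated wreath product $G_m\wr\dotsb\wr G_1$.

\begin{example}
Exactly $b$ two-planes in $\CC^{2b}$ meet four general $b$-planes. The $2k$-planes that meet each of the four in dimension $k$ are the sums of $k$ of these two-planes, and their Galois group is $S_b$ acting on $k$-subsets~\cite{Va06}. So both kinds of basic groups occur. For $b=3$, the flags consisting of such a two-plane inside such a four-plane solve a Schubert problem with six solutions and Galois group $S_3$~\cite{RSSS}. It has a tower with $G_1=S_3$ and $G_2=S_2$, in which the two-plane is chosen first. Here the Galois group is a proper subgroup of $G_2\wr G_1$.\hfill$\diamond$
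\end{example}

\begin{corollary}\label{C:primitive}
A nontrivial Schubert problem on a flag manifold of type $A$ either has a basic Galois group, or else its branched cover factors through that of a nontrivial Schubert problem with fewer solutions. In particular, if its Galois group is primitive, then it is basic.
\end{corollary}

\begin{proof}
These are the cases $m=1$ and $m\geq2$ of Theorem~\ref{Th:main}. In the second, $L(A^1)$ is a proper intermediate field, so the group is imprimitive.
\end{proof}

For instance, the action of $W(E_6)$ on the 27 lines is primitive and not basic, so it is not the Galois group of any Schubert problem in type $A$.

\begin{corollary}\label{C:factors}
Every composition factor of a Schubert Galois group in type $A$ is a composition factor of a doubly transitive group. A nontrivial Schubert Galois group in type $A$ has even order, and a nilpotent one is a $2$-group.
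\end{corollary}

\begin{proof}
Let $N_j$ be the kernel of the action of $\Gal_{\ulambda}$ on the conjugates of $A^j$. The conjugates of $A^j$ fall into blocks lying over those of $A^{j-1}$, and $N_{j-1}$ acts on each block as a normal subgroup of a copy of $G_j$. So $N_{j-1}/N_j$ is a subdirect product of normal subgroups of $G_j$, and its composition factors are among those of $G_j$. As an abstract group, every basic group has a faithful doubly transitive action. This proves the first statement. The others hold because each $G_j$ is a subquotient of $\Gal_{\ulambda}$, basic groups have even order, and the only nilpotent basic group is $S_2$.
\end{proof}

By the classification of doubly transitive groups~\cite[\S7.7]{DM}, a nonabelian composition factor is thus an alternating, linear, or symplectic group, one of $\mathrm{PSU}_3(q)$, ${}^2B_2(q)$, ${}^2G_2(q)$, or $G_2(2^f)$, a Mathieu group, $HS$, or $Co_3$. No group $F_4(q)$, $E_6(q)$, $E_7(q)$, or $E_8(q)$ occurs, and neither does the Monster. Only this list depends on the classification of finite simple groups.

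By Lemma~\ref{L:dictionary} and induction on the index of $\Gamma_F$, Theorem~\ref{Th:main} follows from the next statement, in which the quiver and the dimension vector are arbitrary.

\begin{theorem}\label{Th:step}
Let $F$ be an isolated flag in the generic representation $M$, with $\Gamma_F\neq\Gamma$. There is an isolated flag $A\subset F$ with $\Gamma_F\subsetneq\Gamma_A$ such that $\Gamma_A$ acts on $\Gamma_A/\Gamma_F$ as a basic group.
\end{theorem}

\subsection{Proof of Theorem~\ref{Th:step}}
We will use the following result of Beaumont and Peterson.

\begin{proposition}[\cite{BP}]\label{P:BP}
Suppose that $G\subseteq S_b$ is transitive on the subsets of $[b]$ of each size and does not contain the alternating group. Then $(b,|G|)$ is one of $(5,20)$, $(6,120)$, $(9,504)$, or $(9,1512)$.
\end{proposition}

We may replace $F$ by a flag that is minimal among its isolated subflags with stabilizer $\Gamma_F$. Set $\sigma:=\sigma_F$. Stability and factors refer to $\sigma$ unless we say otherwise. These notions are preserved by $\Gamma$.\medskip

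\noindent{\bf Step 1: The flag $A$.}
Call a null subflag of $F$ \demph{admissible} if $\Gamma_F$ preserves its component. The zero flag is admissible and $F\neq0$. Let $A$ be maximal among the proper admissible subflags, and let $C$ be its component. The core of $C$ is an isolated proper subflag of $F$, with stabilizer $\Gamma_C$ by Theorem~\ref{Th:core}. The minimality of $F$ gives $\Gamma_F\subsetneq\Gamma_C$.

By Lemma~\ref{L:constant}, the sum of all members of $C$ is null in $F$. It is fixed by $\Gamma_C$, so it is admissible and different from $F$. It therefore equals $A$. Thus $C=\{A\}$, the flag $A$ is isolated, and $\Delta:=\Gamma_A$ properly contains $\Gamma_F$.\medskip

\noindent{\bf Step 2: The quotient $F/A$.}
Choose a stable subchain of the semistable chain $F/A$, and let $J_1,\dotsc,J_k\subseteq F/A$ represent the distinct isomorphism classes among its $\Gamma_F$-conjugates. The ways to select one subchain of $F/A$ from each of these classes are parametrized by $\prod_i\mathbb{P}\Hom(J_i,F/A)$. The sum of any selection is direct. The preimages of these sums in $F$ form an irreducible family of null subflags of one type, and $\Gamma_F$ preserves this family. So they are admissible, and the maximality of $A$ gives
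\[
 F/A\ =\ J_1\oplus\dotsb\oplus J_k\,.
\]
The $J_i$ are then the only stable subchains of $F/A$, and $\Gamma_F$ permutes them transitively.

No $J_i$ is a factor of $A$. Otherwise all of them would be. For $h\in\Delta$, the flag $A$ is null in $hF$, so the natural map $F/A\to M/hF$ would vanish by~\eqref{Eq:factor}. This would give $hF=F$ for all $h\in\Delta$, contrary to Step 1.

If $k=1$, then $A$ is a maximal proper null subflag of $F$, and $\Delta$ is doubly transitive on $\Delta F$ by Theorem~\ref{Th:transitive}. We assume from now on that $k\geq2$.\medskip

\noindent{\bf Step 3: Sums of conjugates.}
Let $A^i\subseteq F$ be the preimage of $J_i$, and let $A^1,\dotsc,A^k,\dotsc,A^b$ be the $\Delta$-orbit of $A^1$. For $i\in[b]$ and $T\subseteq[b]$, set
\[
 J_i\ :=\ A^i/A\qquad\text{and}\qquad A^T\ :=\ A+\sum_{i\in T}A^i\,.
\]
The $J_i$ are stable, they have a common dimension vector, and none is a factor of $A$. They are also pairwise non-isomorphic. Indeed, if $J_i\simeq J_1$, then $A^i\subseteq F$ by~\eqref{Eq:factor}, so $i=1$ by Step 2, and the general case follows by conjugation. Hence
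\[
 \Hom(A^i,J_j)=0\qquad\text{for }i\neq j\,.
\]
In particular, $\Hom(A^1,F/A^1)=0$. As $A^1$ is null in $F$, it is isolated, and so is every $A^i$. Subtracting $\chi(A^1,M/F)=0$ from $\chi(A^1,M/A^1)=0$ gives $(k-1)\chi(A^1,J_1)=0$. Therefore $\chi(A^i,J_j)=0$ for all $i,j$, and
\begin{equation}\label{Eq:orthogonal}
 \cR(A^i,J_j)\ \text{ is acyclic for }i\neq j\,,\quad\text{while}\quad H^1\cR(A^i,J_i)\neq0\,.
\end{equation}

We claim that every $A^T$ is isolated, and that $A^i\subseteq A^T$ only when $i\in T$. For $i\notin T$, consider the natural map
\[
 f\ \colon\ \bigoplus_{j\in T}J_j\ \longrightarrow\ M/A^i\,.
\]
The exact functor $\cR(A^i,-)$ takes its source and its target to acyclic complexes. Applied to the image of $f$, it has $H^0=0$ because the image lies in the target, and $H^1=0$ because the image is a quotient of the source. So it also takes the kernel and the cokernel of $f$ to acyclic complexes.

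The cokernel is $M/A^{T\cup\{i\}}$. Thus $\Hom(A^i,M/A^U)=0$ whenever $i\in U$. For $U$ nonempty, $A^U$ is the sum of these $A^i$, so it is isolated, as is $A^\emptyset=A$. Next, if $A^i\subseteq A^T$, then $J_i$ is a quotient of $\ker f$, which forces $H^1\cR(A^i,J_i)=0$. This contradicts~\eqref{Eq:orthogonal} and proves the claim.\medskip

\noindent{\bf Step 4: Changing the stability.}
We show that for $p=1,2$, the flag $A^{[p-1]}$ is a maximal proper null subflag of $A^{[p]}$. Set $\tau:=\sigma_A$. By bilinearity,
\begin{equation}\label{Eq:convex}
 \sigma_{A^{[p]}}\ =\ \Bigl(1-\frac pk\Bigr)\tau+\frac pk\,\sigma\,.
\end{equation}

Let $w$ be the position of $(M,A,A^1)$, which is also that of $(M,A,A^2)$. For a triple $(N,G,G')\in X_w(\Kb)$ we have $G\subseteq G'$. The complex $\cR(A^1,N/G')$ is acyclic at $(M,A,A^1)$, and $\cR(A^1,G'/G)$ is acyclic at $(M,A,A^2)$, by~\eqref{Eq:orthogonal}. Both are complexes of vector bundles on the irreducible variety $X_w$, so at some point both are acyclic. There $\cR(A^1,N/G)$ is acyclic. By~\eqref{Eq:exact}, $H^1\cR(Y,N/G)=0$ for every $Y\subseteq A^1$. Since $\tau=\chi(-,N/G)$, this shows that $A^1$ is $\tau$-semistable.

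By conjugation, every $A^i$ is $\tau$-semistable. As $\tau(A)=0$, so are $A$, the $J_i$, and the extension $A^{[2]}$ of $J_2$ by $A^1$. Now~\eqref{Eq:convex} shows that $A^{[p-1]}$ is null in $A^{[p]}$. Both $\tau$ and $\sigma$ are nonnegative on subflags of $A^{[p]}$, so~\eqref{Eq:convex} also shows that $\sigma$ vanishes on every null subflag of $A^{[p]}$. Maximality follows, since $A^{[p]}/A^{[p-1]}\simeq J_p$ is $\sigma$-stable.\medskip

\noindent{\bf Step 5: The group.}
Let $G\subseteq S_b$ be the group of permutations of $A^1,\dotsc,A^b$ induced by $\Delta$. By Step 3, the $\Delta$-set $\Delta F$ is the $G$-orbit of the subset $[k]$, and $k<b$ because $\Delta\neq\Gamma_F$.

Apply Theorem~\ref{Th:transitive} to $A^1$, its null subflag $A$, and $F'=A^T$. This is permitted by Steps 3 and 4, and it shows that the stabilizer in $G$ of any subset $T$ is transitive on $[b]\smallsetminus T$. By induction on $t$, the group $G$ is transitive on the subsets $T$ of each size $t$, and on the pairs $(T,j)$ with $|T|=t$ and $j\notin T$. In particular, it is doubly transitive on $[b]$, which settles the case $k=b-1$.

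Suppose that $2\leq k\leq b-2$. It remains to exclude the exceptions in Proposition~\ref{P:BP}. For $b=5$ there are $30$ pairs $(T,j)$ with $|T|=2$, and for $b=9$ there are $630$ pairs with $|T|=4$. These numbers divide $|G|$, which rules out the orders $20$, $504$, and $1512$.

Finally, let $b=6$, so that $k\in\{2,3,4\}$. Let $T:=\{1,2,3\}$ and $j,l\notin T$. By Step 4 and double transitivity, Theorem~\ref{Th:transitive} applies to $A^{\{1,j\}}$, its null subflag $A^1$, and $F'=A^T$. It gives $\gamma\in\Gamma$ that fixes $A^1$ and $A^T$ and takes $A^{\{1,j\}}$ to $A^{\{1,l\}}$. Then $\gamma$ also takes $A^{T\cup\{j\}}$ to $A^{T\cup\{l\}}$. For each of the three values of $k$, it therefore takes some member of $\Delta F$ to a member of $\Delta F$. Since $\Gamma_F\subseteq\Delta$, this implies that $\gamma\in\Delta$. It follows that $G$ is transitive on the $180$ triples $(i,T,j)$ with $|T|=3$, $i\in T$, and $j\notin T$. So $|G|\neq120$.

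Thus $G$ contains the alternating group, and $\Delta F$ is the set of all $k$-subsets of $[b]$. This proves Theorem~\ref{Th:step}, and with it Theorem~\ref{Th:main}.\hfill$\Box$

\begin{remark}\label{R:open}
Theorem~\ref{Th:main} leaves two questions. The first is whether every $G_j$ is a full symmetric group, acting on points or on subsets, as the computations in~\cite{GIVIX,SW} suggest. Our method determines orbits on pairs of flags, where there are finitely many positions, and it does not produce a transposition. The second is which subgroup of $G_m\wr\dotsb\wr G_1$ is the Galois group. We also note that while the base of each of our fibrations is a Schubert problem, we do not assert that the fiber is one, as the definition of fibration in~\cite{GIVIX,SWY} requires.\hfill$\diamond$
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
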